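\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{a4wide}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nl}{\underline N}
\newcommand{\Nu}{\overline N}
\newcommand{\E}{\mathsf E}
\newcommand{\W}{\mathbb W}
\newcommand{\G}{\mathbb G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
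\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\sfm}{\mathsf m}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfe}{\mathsf e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Huygens principle for large solutions]{Huygens principle and particle-fluid decomposition for large solutions of the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Boltzmann equation in $\R^3$ for hard spheres, cutoff hard potentials and Maxwellian molecules. The initial datum is an integrable perturbation of a Maxwellian, of finite relative entropy and of arbitrary size. We prove that every renormalized solution in the DiPerna--Lions--Masmoudi class develops the wave pattern known for small solutions. In $L^1$, on balls of any polynomial radius, the perturbation equals an explicit Huygens wave of size $t^{1/2}$ up to an error $o(t^{1/2})$. Once a particle-like part is removed, it equals the sum of Huygens, diffusion and Riesz waves up to $o(t^{-3/4})$ in time-averaged $L^2$. No regularity, a priori bound or conservation of energy is assumed.

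The proof truncates the solution at a family of hotter Maxwellians. This produces five local conservation laws whose defects are controlled by the entropy dissipation without logarithmic loss. A trilinear collision estimate and compensated integrability then show that the whole nonlinearity is an $L^1$ source in space-time.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
We study the Cauchy problem
\begin{equation}\label{BE}
\pa_tF+\xi\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0\ge0,\qquad (t,x,\xi)\in\R^+\times\R^3\times\R^3,
\end{equation}
where
\[
Q(F,G)=\int_{\R^3\times S^2}B\,(F'G'_*-FG_*)\,d\sigma\, d\xi_*,\qquad
\xi'=\frac{\xi+\xi_*}2+\frac{|v|}2\sigma,\quad \xi'_*=\frac{\xi+\xi_*}2-\frac{|v|}2\sigma .
\]
Here $v=\xi-\xi_*$ and $\cos\theta=\sigma\cdot v/|v|$. The collision kernel is
\begin{equation}\label{kernel}
B=|v|^\gamma b(\cos\theta),\qquad 0\le\gamma\le1,\qquad 0<b\le C,
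\end{equation}
and $b$ may be taken even. The bound on $b$ is Grad's cutoff assumption, as used in \cite{LWW}, written in the variable $\sigma$. Hard spheres correspond to $\gamma=1$ with $b$ constant.

The gas is at equilibrium $M=(2\pi)^{-3/2}e^{-|\xi|^2/2}$ at spatial infinity. Put
\[
X=F'F'_*,\qquad Y=FF_*,\qquad d\mu=B\,d\sigma\,d\xi_*\,d\xi .
\]
The local relative entropy and the local entropy dissipation are
\[
\mathfrak h=\int\Big(F\log\frac FM-F+M\Big)d\xi,\qquad D=\frac14\int(X-Y)\log\frac XY\,d\mu .
\]
Our only assumption on the datum is
\begin{equation}\label{data}
H_0:=\int\mathfrak h(F_0)\,dx<\infty,\qquad I_0:=\iint(1+|\xi|^2)|F_0-M|\,d\xi\, dx<\infty .
\end{equation}
If $F_0=M$ for large $|x|$, the second condition follows from the first.

\begin{definition}\label{def}
A nonnegative $F\in C([0,\infty);L^1_{loc}(\R^6))$ with $F(0)=F_0$ is an \emph{admissible solution} if the following hold.
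\begin{enumerate}
\item $Q(F,F)/(1+F/M)\in L^1_{loc}$ and $M(\pa_t+\xi\cdot\nabla_x)\log(1+F/M)=Q(F,F)/(1+F/M)$.
\item There is a measure $\Sigma(t)$ on $\R^3$, with values in the nonnegative symmetric matrices, such that
\[
\pa_t\!\int F\,d\xi+\dv_x\!\int\xi F\,d\xi=0,\qquad
\pa_t\!\int\xi F\,d\xi+\dv_x\Big(\int\xi\otimes\xi F\,d\xi+\Sigma\Big)=0 .
\]
\item $\int\mathfrak h(t)\,dx\le H_0$ for all $t$, $\ \int\tr\Sigma(t)\le 2H_0$ for almost all $t$, and $\int_0^\infty\!\!\int D\,dx\,dt\le H_0$.
\end{enumerate}
\end{definition}

Such a solution exists whenever $H_0<\infty$. This is the theorem of DiPerna and Lions \cite{DL}, extended to a Maxwellian at infinity by Lions \cite{Lions-inf} and completed with the defect measure $\Sigma$ by Lions and Masmoudi \cite{LM}; see \cite{Golse,SR} for this formulation. Our aim is to find the space-time structure of all these solutions for large $t$.

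\subsection{Notations}
We write $\jp\xi=(1+|\xi|^2)^{1/2}$ and $\log_+=\max(\log,0)$. For functions of $\xi$, $|f|_p$ is the $L^p_\xi$ norm and $|f|_\nu=|\jp\xi^{\gamma/2}f|_2$. For functions of $(x,\xi)$ we set
\[
\|f\|=\Big(\iint|f|^2M^{-1}\,d\xi\,dx\Big)^{1/2},\qquad \|f\|_{\ell^1}=\sum_{n\in\mathbb Z^3}\|\one_{x\in n+[0,1)^3}f\| .
\]
The collision invariants $\psi=(\psi_0,\dots,\psi_4)=(1,\xi_1,\xi_2,\xi_3,(|\xi|^2-3)/\sqrt6)$ are orthonormal in $L^2(Md\xi)$. A hat denotes the Fourier transform in $x$, with dual variable $k$. The sound speed is $\cc=\sqrt{5/3}$. The notation $\lesssim$ hides a constant which, in Sections \ref{sec:pre} and \ref{sec:tri}, depends only on the kernel and on fixed numerical parameters.

\subsection{Review of previous works and main difficulties}
A small localized disturbance of a three-dimensional gas splits into a Huygens wave on the sphere $|x|=\cc t$, a diffusion wave in the region $|x|\lesssim\sqrt t$, and a Riesz wave between them. For the compressible Navier--Stokes equations this was shown by Hoff and Zumbrun \cite{HZ} and by Liu and Wang \cite{LW}. For the Boltzmann equation, decay in global norms goes back to the spectral theory in \cite{EP,NI}; see also \cite{UY}. Liu and Yu \cite{LY04,LY06} constructed the Green's function for hard spheres and separated its particle-like and fluid-like parts. Lin, Wang and Wu obtained the nonlinear three-dimensional structure for hard spheres in \cite{LWW-hs}, and for $0\le\gamma<1$ in \cite{LWW}, which is the starting point of this paper. A refined one-dimensional expansion is given in \cite{CWW}. All of these results are perturbative. The datum must be small in a weighted $L^\infty$ or Sobolev norm, and smallness is what closes the nonlinear iteration.

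For large data, renormalized solutions are the only global solutions available in general, and a recent preprint \cite{OA} reports that they are not unique on the torus. In bounded geometries they approach Maxwellians, with no rate \cite{Des,Lions-FIO}. Rates are known under a priori bounds on the solution \cite{DV,GMM}, and for bounded data of large amplitude but small relative entropy \cite{DHWY}. See \cite{HJKLP} for a recent conditional criterion. We know of no published description of the wave pattern of \eqref{BE} without smallness or a priori bounds. There are three obstacles.

First, momentum and energy are not known to be locally conserved. One must use approximate conservation laws, and the usual estimates of their defects \cite{BGL,GL,GSR} truncate large velocities at a logarithmic level. Here the defects change the amplitudes of the waves, so they have to be integrable over all of space-time. No logarithm can be lost.

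Second, the entropy inequality does not exclude small regions of very high density at late times. There the collision frequency is unbounded while the dissipation may be small. We must show that such regions exchange only a finite total amount of mass, momentum and energy with the rest of the gas.

Third, the dissipation vanishes at vacuum and at every Maxwellian. It therefore gives no direct control of the set where $F$ is far from $M$.

\subsection{Key ingredients and ideas}

\subsubsection{Truncation at a family of Maxwellians}
If $N$ is a Maxwellian, the failure of $\log(N/F)$ to be a collision invariant is exactly $\log(X/Y)$, the factor which appears in $D$. The positive part $\log_+(N/F)$ keeps this property, except in collisions which pair a velocity where $F<N$ with one where $F>N$. We cut $F$ at a Maxwellian $N_\alpha$ hotter than $M$ and average over the parameter $\alpha\in\R^5$. An integration by parts in $\alpha$ then expresses all five truncated collision invariants through the functions $\log_+(N_\alpha/F)$. The device is reminiscent of Kruzhkov's entropies \cite{Kr}, with Maxwellians in the role of constants.

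\subsubsection{A trilinear estimate and compensated integrability}
The remaining collisions are bounded by one trilinear functional $\cI(F)$. We prove that, at high density, $\cI(F)\lesssim D+(\det\mathsf A)^{1/3}$, where $\mathsf A$ is the mass-momentum tensor of the part of $F$ which was cut off. In other words, a dense region which interacts with the gas either dissipates entropy or has pressure. Serre's compensated integrability \cite{Serre} controls the second term. Serre applied it to renormalized solutions of finite total mass. We apply it to the excess part, and a second time to the square of the truncated perturbation. The second application deals with vacuum and with other equilibria.

\subsubsection{Particle-fluid decomposition with $L^1$ sources}
These estimates show that the truncated perturbation solves the linearized equation with a source in $L^1(\R^+\times\R^6)$. We decompose it in the spirit of the Mixture Lemmas of \cite{LY04,LWW}, working in weighted $L^1$ spaces as in \cite{GMM}. A small power of $t$ is lost in the velocity weight. The loss does not affect the leading waves, because they see only the five conservation defects.

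\subsection{Main result}
Let $A_0$, $A_2$, $A_3>0$ be the sound damping, thermal diffusion and viscosity coefficients of the linearized equation; see \eqref{eig}. Let
\[
g_a(z)=(4\pi a)^{-1/2}e^{-z^2/4a},\qquad G_a(x)=(4\pi a)^{-3/2}e^{-|x|^2/4a}.
\]
With $r=|x|$ and $\omega=x/r$, define
\begin{gather*}
\Psi_0=\frac{g_{A_0t}(r-\cc t)-g_{A_0t}(r+\cc t)}{4\pi\cc r},\qquad
\Psi_1=-\frac{g'_{A_0t}(r-\cc t)+g'_{A_0t}(r+\cc t)}{4\pi r},\\
\Psi_2=\frac1{4\pi r}\Big(\int_{-r}^rg_{A_3t}(z)\,dz-\int_{\cc t-r}^{\cc t+r}g_{A_0t}(z)\,dz\Big).
\end{gather*}
The wave pattern which carries mass $\sfm$, momentum $\sfp$ and energy $\sfe$ is
\begin{align}\label{wave}
\mathcal W=\Big\{&\Big(\sfm-\frac{2\sfe}5\Big)G_{A_2t}\,\frac{5-|\xi|^2}2
+\xi\cdot\Big[G_{A_3t}\,\sfp+(\nabla^2\Psi_2)\sfp-\frac{2\sfe}3\nabla\Psi_0\Big]\\
&+\frac{|\xi|^2}5\Big[\frac{2\sfe}3\Psi_1-\cc^2\,\sfp\cdot\nabla\Psi_0\Big]\Big\}M.\notag
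\end{align}
The terms with $G$ are diffusion waves, and $\nabla^2\Psi_2$ contains the Riesz wave. The leading part of $\mathcal W$ on the sound front is the Huygens wave
\begin{equation}\label{huy}
\mathcal H=\frac1{t^2}\,\mathcal H_0\Big(\frac{r-\cc t}{\sqrt t},\omega,\xi\Big),\qquad
\mathcal H_0(z,\omega,\xi)=-\frac{\frac23\sfe+\cc\,\sfp\cdot\omega}{4\pi\cc}\,g'_{A_0}(z)\Big(\frac{|\xi|^2}5+\frac{\xi\cdot\omega}\cc\Big)M .
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{kernel} and \eqref{data}, and let $F$ be any admissible solution. Put
\[
\sfm=\iint(F_0-M)\,d\xi\,dx,\qquad \sfp=\iint\xi(F_0-M)\,d\xi\,dx .
\]
There are a number $\sfe$ and a function $0\le F^e\le F$ such that the following hold for every $\ell\ge2$ and $\eta>0$.
\begin{enumerate}
\item[(i)] As $t\to\infty$,
\[
\int_{|x|\le t^\ell}\int_{\R^3}|F-M-\mathcal H|\,d\xi\,dx=o(t^{1/2}).
\]
\item[(ii)] For $T\ge2$, on $\Omega_T=[T,2T]\times\{|x|\le T^\ell\}\times\R^3$ we have $F=M+\mathcal W+F^e+R_*+R_\sharp$, where
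\[
\|R_*\|_{L^1(\Omega_T)}=O(T^\eta),\qquad \frac1T\int_T^{2T}\|R_\sharp(t)\|\,dt=o(T^{-3/4}).
\]
\item[(iii)] The set $\{F^e>0\}\subset\R^+\times\R^6$ has finite $M\,d\xi\,dx\,dt$-measure, and $\iint F^e(t)\,d\xi\,dx\to0$ as $t\to\infty$.
\item[(iv)] If $F$ conserves energy locally and $\sup_t\iint|\xi|^3F\one_{F>2M}\,d\xi\,dx<\infty$, then $\sfe=\frac12\iint|\xi|^2(F_0-M)\,d\xi\,dx$.
\end{enumerate}
\end{theorem}

Thus $F^e+R_*$ is the particle-like part of the solution and $\mathcal W+R_\sharp$ is its fluid-like part. The theorem identifies the local profile of $F$ itself in both wave zones.

\begin{corollary}\label{cor}
Under the same assumptions,
\[
t^2(F-M)\big(t,(\cc t+\sqrt t\,z)\omega,\xi\big)\longrightarrow\mathcal H_0(z,\omega,\xi)\qquad(t\to\infty)
\]
in $L^1([-z_0,z_0]\times S^2\times\R^3)$ for every $z_0$. Moreover, with $\mathbb P$ the projection onto divergence-free fields,
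\[
\lambda^{3/2}(F-M)(\lambda t,\sqrt\lambda\,y,\xi)\longrightarrow
\Big\{\Big(\sfm-\frac{2\sfe}5\Big)G_{A_2t}(y)\frac{5-|\xi|^2}2+\xi\cdot\mathbb P(G_{A_3t}\,\sfp)(y)\Big\}M\qquad(\lambda\to\infty)
\]
locally in measure on $(0,\infty)\times\R^3\times\R^3$.
\end{corollary}

\begin{remark}
The errors are smaller than the waves. Indeed $t^{-1/2}\|\mathcal H(t)\|_{L^1}$ has a positive limit unless $\sfp=0$ and $\sfe=0$, and $\|\mathcal W(t)\|$ is of exact order $t^{-3/4}$ unless all three amplitudes vanish. In particular, every admissible solution with $\sfp\ne0$ satisfies $\|F(t)-M\|_{L^1}\gtrsim t^{1/2}$ for large $t$. The waves carry all of the initial excess mass and momentum, in spite of the defect measure $\Sigma$.
\end{remark}

\begin{remark}
We do not prove that renormalized solutions conserve energy. In general $\sfe$ depends on the solution; it is given by \eqref{amplitude}. Unlike the small-data estimates of \cite{LWW}, our conclusions hold in integral norms and in measure, since $F$ need not be locally bounded. Soft potentials and non-cutoff kernels are not treated here.
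\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:pre} recalls the linear theory, introduces the truncation and proves the collision estimates. Section \ref{sec:lin} studies the linearized equation with $L^1$ sources. Section \ref{sec:non} establishes a global space-time bound for admissible solutions and deduces the main theorem. The trilinear estimate is proved in Section \ref{sec:tri}.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic properties of the linearized operator}
Let $\cL u=Q(M,u)+Q(u,M)$ and $Lf=M^{-1/2}\cL(M^{1/2}f)$. Let $\mathrm P_0$ be the orthogonal projection of $L^2_\xi$ onto $\ker L=\operatorname{span}\{\psi_j\sqrt M\}$, and $\mathrm P_1=\mathrm{Id}-\mathrm P_0$. The following facts are classical \cite{Grad,Caf,UY}; see also \cite[Section 2]{LWW}. We have $L=-\nu+K$, with $\nu_0\jp\xi^\gamma\le\nu\le\nu_1\jp\xi^\gamma$, and
\begin{equation}\label{gap}
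-\langle Lf,f\rangle\gtrsim|\mathrm P_1f|_\nu^2 .
\end{equation}
The kernel $\mathsf k$ of $K$ is real and symmetric, and for each $0<a<1$,
\[
|\mathsf k(\xi,\xi_*)|\lesssim\frac1{|v|}\exp\Big\{-\frac a8\Big(|v|^2+\frac{(|\xi|^2-|\xi_*|^2)^2}{|v|^2}\Big)\Big\}.
\]
For any $a>0$, the integral of the right side in $\xi_*$ is $O(\jp\xi^{-1})$. The bracket is at least $2\big||\xi|^2-|\xi_*|^2\big|$. Hence, for $|\vartheta|<1/4$,
\begin{equation}\label{schur}
\int|\mathsf k(\xi,\xi_*)|\,e^{\vartheta(|\xi|^2-|\xi_*|^2)}\,d\xi_*\lesssim\jp\xi^{-1}.
\end{equation}
Schur's test also gives $|\jp\xi^nKf|_2\lesssim|\jp\xi^{n-1}f|_2$ for every $n$.

Let $K^r$ have kernel $\mathsf k\,\one\{|\xi|\le r,\ |\xi_*|\le r,\ |v|\ge1/r\}$. This kernel is bounded and compactly supported. For the kernel of $K-K^r$, the integral in \eqref{schur} tends to zero uniformly in $\xi$ as $r\to\infty$. We write $\cK$ and $\cK^r$ for the conjugates of $K$ and $K^r$ by $\sqrt M$, so that $\cL=-\nu+\cK$.

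\subsection{Review of the linearized Boltzmann equation}
We use the following form of the spectral decomposition \cite{EP,NI,UY}, which is also recalled in \cite[Section 2.2]{LWW}. There are $k_0,c>0$ such that, in operator norm on $L^2_\xi$,
\begin{equation}\label{semigroup}
e^{t(L-i\xi\cdot k)}f=\one_{|k|\le k_0}\sum_{j=0}^4e^{\lambda_j(k)t}\Big(\int f\phi_j\,d\xi\Big)\phi_j+O(e^{-ct})f .
\end{equation}
For $|k|\le k_0$ one has $(L-i\xi\cdot k)\phi_j=\lambda_j\phi_j$, $\operatorname{Re}\lambda_j\le-c|k|^2$, and
\begin{equation}\label{eig}
\lambda_j=-ia_j|k|-A_j|k|^2+O(|k|^3),\qquad |\phi_j-\phi_j^0|_2\lesssim|k| .
\end{equation}
The $\phi^0_j$ form a real orthonormal basis of $\ker L$, and with $\tilde k=k/|k|$ they are as follows.
\begin{itemize}
\item $\phi^0_0,\phi^0_1$ are multiples of $(|\xi|^2/5\pm\xi\cdot\tilde k/\cc)\sqrt M$, with $a_0=-a_1=\cc$ and $A_0=A_1$.
\item $\phi_2^0$ is a multiple of $(5-|\xi|^2)\sqrt M$, with $a_2=0$.
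\item $\phi_3^0,\phi_4^0$ are of the form $\xi\cdot e\sqrt M$ with $e\perp k$, with $a_3=a_4=0$ and $A_3=A_4$.
\end{itemize}
We denote by $\G^t$ the semigroup generated by $\cL-\xi\cdot\nabla_x$. It is a contraction for $\|\cdot\|$. From now on we fix $\eps=10^{-3}$.

\begin{lemma}\label{lem:eig}
After decreasing $k_0$, we have $|\phi_j-\phi_j^0|\lesssim|k|\,e^{\eps|\xi|^2}\sqrt M$ pointwise.
\end{lemma}

\begin{proof}
The difference $\phi=\phi_j-\phi_j^0$ satisfies
\[
\big(\nu+i\xi\cdot k+\lambda_j-(K-K^r)\big)\phi=K^r\phi-(i\xi\cdot k+\lambda_j)\phi_j^0 .
\]
For small $k$, $|\nu+i\xi\cdot k+\lambda_j|\ge\nu_0/2$. For large $r$, the operator on the left is inverted by the same Neumann series in $L^2_\xi$ and in $L^\infty_\xi$ with weight $e^{(1/4-\eps)|\xi|^2}$. By \eqref{eig}, the right side is $O(|k|)$ in the second space.
\end{proof}

\subsection{New estimates of the collision operator}\label{sec:coll}
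In this subsection $F\ge0$ is a function of $\xi$ only, with $\mathfrak h<\infty$ and $D<\infty$. Then $F$ has a finite second moment, and $X$ and $Y$ vanish together $\mu$-almost everywhere. Collisions with $X=Y=0$ contribute to none of the integrals of $X-Y$ below. We set
\[
\rho=\int F\,d\xi,\qquad h=\sqrt F-\sqrt M,\qquad q=\sqrt X-\sqrt Y,\qquad \E=\min(1,|h|_2^2),
\]
so that $\E\le\mathfrak h$ and $\int q^2d\mu\le D$.

Let $d\mu_0=b\,d\sigma\,d\xi_*\,d\xi$. Since $Y\le2X+2q^2$, every set $\cA$ of collisions on which $|v|\ge r$ satisfies
\begin{equation}\label{count}
\int_\cA Y\,d\mu_0\le2\int_\cA X\,d\mu_0+2r^{-\gamma}D .
\end{equation}

\subsubsection{The truncation}
For $\alpha\in\R^5$ let $N_\alpha=Me^{\alpha\cdot\psi}$. Fix a smooth probability density $\kappa$ on $\R^5$, supported in a small ball around the point where $\alpha\cdot\psi=1+2\eps|\xi|^2$. On its support,
\[
\Nl:=2e^{\eps|\xi|^2}M\le N_\alpha\le Ce^{3\eps|\xi|^2}M=:\Nu .
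\]
Define
\begin{equation}\label{trunc}
F^\flat=\int\min(F,N_\alpha)\,\kappa(\alpha)\,d\alpha,\qquad w=\int\one_{F<N_\alpha}\,\kappa(\alpha)\,d\alpha,\qquad F^e=F-F^\flat,\qquad u=F^\flat-M .
\end{equation}
For fixed $\xi$, $F^\flat$ is a $C^1$ function of the value $F$, with derivative $w$. We have $w=1$ and $F^e=0$ where $F\le\Nl$, and $w=0$ where $F\ge\Nu$. The reason for the average is the identity
\begin{equation}\label{key}
\psi_jw=-\int\log_+\frac{N_\alpha}F\;\pa_{\alpha_j}\kappa\,d\alpha\qquad(F>0),
\end{equation}
which follows from $\pa_{\alpha_j}\log_+(N_\alpha/F)=\psi_j\one_{F<N_\alpha}$.

Distinguishing the cases $F\le2M$, $2M<F\le\Nu$ and $F>\Nu$, one checks that
\begin{equation}\label{elem}
|u|\le|F-M|,\qquad |u|\lesssim\min(\Nu,\Nu^{1/2}|h|),\qquad |u-2\sqrt Mh|\lesssim\min(h^2,\Nu^{1/2}|h|),\qquad F\one_{F>2M}\lesssim h^2 .
\end{equation}
Where $F>\Nl$ we have $\log(F/M)\gtrsim\jp\xi^2$. Consequently
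\begin{equation}\label{moments}
\int\jp\xi^2F\one_{F>\Nl}\,d\xi\lesssim\mathfrak h,\qquad \int u^2\,\Nu^{-1}d\xi\lesssim\E,\qquad \int\jp\xi^2|u-2\sqrt Mh|\,d\xi\lesssim|h|_2^{3/2}.
\end{equation}
We shall use the quantities
\begin{gather*}
U=\int\psi u\,d\xi,\qquad u^\perp=u-(U\cdot\psi)M,\qquad \zeta=\jp\xi^8u^2,\qquad\rho_\zeta=\int\zeta\,d\xi,\\
\mathsf A=\int(1,\xi)\otimes(1,\xi)\,F^e\,d\xi,\qquad J=(\det\mathsf A)^{1/3}.
\end{gather*}
Note that $\zeta\lesssim1$ and $|U|^2\lesssim\rho_\zeta\lesssim\E$.

The next lemma is a variant of \cite[Lemma 3.1]{GSR}.

\begin{lemma}\label{lem:good}
There is $\eta_0\in(0,1)$ such that, if $|h|_2\le\eta_0$, then $|h|_\nu^2\lesssim D+\E$ and $\E\lesssim D+|U|^2$. For every $F$,
\begin{equation}\label{micro}
|u^\perp|_1\lesssim\sqrt D+\E^{3/4},\qquad \E\lesssim D+|U|^2+\E^2 .
\end{equation}
\end{lemma}

\begin{proof}
The part of $q$ which is linear in $h$ has squared $L^2(\mu)$ norm $-4\langle Lh,h\rangle$. The remaining part $h'h'_*-hh_*$ has norm $O(|h|_2|h|_\nu)$. By \eqref{gap},
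\[
|\mathrm P_1h|_\nu\lesssim\sqrt D+|h|_2\big(|h|_2+|\mathrm P_1h|_\nu\big).
\]
For small $|h|_2$ this gives $|\mathrm P_1h|_\nu\lesssim\sqrt D+|h|_2^2$. By \eqref{moments}, $2\mathrm P_0h=(U\cdot\psi)\sqrt M+O(|h|_2^{3/2})$ in $L^2_\xi$, and $u^\perp=2\sqrt M\,\mathrm P_1h+O(|h|_2^{3/2})$ in $L^1_\xi$. All claims follow when $|h|_2\le\eta_0$. Otherwise $\E\ge\eta_0^2$ and \eqref{micro} is trivial.
\end{proof}

We call $F$ \emph{good} if $|h|_2\le\eta_0$, and \emph{bad} otherwise. For bad $F$ we have $1\lesssim\E$.

\subsubsection{The conservation defects}
Set
\[
Z=e^{|\xi|^2/8}\,\Nu(\xi)F_*,\qquad\Lambda=\min(Z,\sqrt{XZ}),\qquad \cI=\int\Lambda\,d\mu,\qquad \cI^e=\int\Lambda\one_{F_*>\Nl_*}\,d\mu .
\]
The following estimate is proved in Section \ref{sec:tri}.

\begin{proposition}[Trilinear estimate]\label{prop:tri}
One has $\cI\lesssim\rho^{3/2}$. Moreover, there is $\rho_0$ such that $\cI\lesssim D+J$ whenever $\rho\ge\rho_0$.
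\end{proposition}

Put $\Theta=D+\E+J$. The bound $\Lambda\le Z$ gives $\cI^e\lesssim\int\jp\xi^\gamma F\one_{F>\Nl}\,d\xi$. This is $O(\mathfrak h)$ in general, and $O(D+\E)$ for good $F$. Together with Proposition \ref{prop:tri} we obtain
\begin{equation}\label{Ibounds}
\cI\lesssim1+\min(\mathfrak h,D+J),\qquad \cI^e\lesssim\min(\mathfrak h,\Theta).
\end{equation}

\begin{proposition}\label{prop:defect}
Let $S=wQ(F,F)$ and $s=\int\psi S\,d\xi$. Then
\begin{align}
\int\jp\xi^2|S|\,d\xi&\lesssim D+\sqrt{D\,\cI},\label{S1}\\
|s|&\lesssim D+\sqrt{D\,\cI^e},\label{S2}\\
\int\jp\xi^9|u|\,|S|\,d\xi&\lesssim D+\sqrt{D\,\Theta},\label{S3}\\
|S-\cL u|_1&\lesssim\Theta.\label{S4}
\end{align}
\end{proposition}

\begin{proof}
On $\{F\le\Nu\}$ we have $\log(Z/Y)\ge|\xi|^2/8$. We claim that, on this set,
\begin{equation}\label{point}
|X-Y|\Big(1+\log\frac ZY\Big)\lesssim(X-Y)\log\frac XY+|q|\sqrt\Lambda .
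\end{equation}
First, $\min(X,Y)\le\min(X,Z)\le\Lambda$, so
\begin{equation}\label{XY}
|X-Y|=q^2+2|q|\sqrt{\min(X,Y)}\le q^2+2|q|\sqrt\Lambda .
\end{equation}
Next write $Z/Y=e^{3a}$ with $a\ge0$. If $|\log(X/Y)|\ge a$, then $|X-Y|\log(Z/Y)\le3(X-Y)\log(X/Y)$. If not, then $X<Z$ and
\[
\sqrt\Lambda=(XZ)^{1/4}\ge e^{a/2}\sqrt{\max(X,Y)} .
\]
In that case $|X-Y|\log(Z/Y)\le6a|q|\sqrt{\max(X,Y)}\lesssim|q|\sqrt\Lambda$. This proves \eqref{point}. By the Cauchy--Schwarz inequality,
\[
\int\jp\xi^2w|X-Y|\,d\mu\lesssim D+\sqrt{D\,\cI},
\]
which is \eqref{S1}.

This absolute convergence allows us to symmetrize. With $\Delta\varphi=\varphi+\varphi_*-\varphi'-\varphi'_*$,
\[
s_j=\frac14\int(X-Y)\,\Delta[\psi_jw]\,d\mu .
\]
We insert \eqref{key}. Fix $\alpha$ and let $y=\log(N_\alpha/F)$. Since $\log N_\alpha$ is a collision invariant, $\Delta y=\log(X/Y)$. For real numbers $y,y_*$,
\[
0\le y_++(y_*)_+-(y+y_*)_+\le y_+\one_{y_*<0}+(y_*)_+\one_{y<0}.
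\]
Hence $|\Delta[y_+]|$ is at most $|\log(X/Y)|$ plus four terms. One of them is $y_+\one_{y_*<0}$, and the others are its images under the collision symmetries. Also
\[
y_+\one_{y_*<0}\le\log(Z/Y)\,\one_{F\le\Nu}\one_{F_*>\Nl_*}.
\]
Now \eqref{point} gives \eqref{S2}.

For \eqref{S3}, use \eqref{XY} and $\jp\xi^9|u|\lesssim1$. The left side is
\[
\lesssim D+\sqrt D\,\Big(\int\jp\xi^{18}u^2\Lambda\,d\mu\Big)^{1/2}.
\]
For bad $F$ the last integral is $\lesssim\cI\lesssim\Theta$. For good $F$ we use $\Lambda\le Z$, and it is $\lesssim\E\int\jp\xi^\gamma F\,d\xi\lesssim\E(1+|h|_\nu^2)\lesssim\Theta$.

For bad $F$, \eqref{S4} follows from \eqref{S1}, \eqref{Ibounds} and $|\cL u|_1\lesssim1$. For good $F$ write
\[
S-\cL u=(w-1)Q(F,F)+\cL F^e+Q(F-M,F-M).
\]
We use $|Q(f,g)|_1\lesssim|f|_1|\jp\xi^\gamma g|_1+|g|_1|\jp\xi^\gamma f|_1$. By \eqref{elem} and $F-M=2\sqrt Mh+h^2$, the last two terms are $O(|h|_\nu^2)$ in $L^1_\xi$. The $L^1_\xi$ norm of the first is at most
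\[
\int\one_{F>2M}(3Y+2q^2)\,d\mu\lesssim|h|_\nu^2+D .
\]
Lemma \ref{lem:good} completes the proof.
\end{proof}

\subsubsection{Detecting bad states}

\begin{lemma}\label{lem:rigid}
For every $F$ one has $\E^2\lesssim D+J+\rho_\zeta^2$.
\end{lemma}

\begin{proof}
For good $F$, Lemma \ref{lem:good} gives $\E\lesssim\min(1,D)+\rho_\zeta$, which suffices. For bad $F$ we need $D+J+\rho_\zeta\gtrsim1$. So it is enough to show that $|h_n|_2\to0$ for any sequence $F_n$ along which $D+J+\rho_\zeta\to0$.

Since $|u_n|\ge\min(|F_n-M|,M)$, we have $F_n\to M$ locally in measure. In particular the set
\[
\Gamma_n=\{|\xi|\le1:\ M/2\le F_n\le2M\}
\]
fills the unit ball up to measure $o(1)$. On $\{F\le\Nu\}$ we have $Y\le2q^2+2\Lambda$. Thus, for large $n$,
\[
\rho_n\lesssim\int\one_{\xi\in\Gamma_n}Y\,d\mu\lesssim D_n+\cI_n .
\]
By Proposition \ref{prop:tri}, $\rho_n\le\rho_0$ for large $n$.

Fix $r\ge2$ and apply \eqref{count} to $\cA=\{\xi\in\Gamma_n,\ |\xi_*|>r\}$. A sphere of radius at least $r/4$ has only a fraction $O(r^{-2})$ of its area in the unit ball. Exchanging pre- and post-collisional velocities, we get $\int_\cA X\,d\mu_0\lesssim\rho_0^2r^{-2}$. Hence
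\[
\int_{|\xi|>r}F_n\,d\xi\lesssim D_n+r^{-2}.
\]

Finally consider the collisions with
\[
\xi\in\Gamma_n,\qquad|\xi_*|\le r,\qquad F_n(\xi_*)>32M_*,\qquad F_n(\xi')\le2M',\qquad F_n(\xi'_*)\le2M'_* .
\]
They satisfy $Y\ge16MM_*\ge4X$, and so $Y\le4q^2$. For fixed $\xi_*$, the maps $(\xi,\sigma)\mapsto\xi'-\xi_*$ and $(\xi,\sigma)\mapsto\xi'_*-\xi_*$ send Lebesgue measure on $\{|v|\le r+1\}\times S^2$ to a finite measure which does not depend on $\xi_*$. It is absolutely continuous, because it is rotation invariant and its radial part is the law of $|v|\cos(\theta/2)$. The set $\{F_n>2M,\ |\xi|\le r+1\}$ has measure $o(1)$. Therefore the last two conditions remove a set of $(\xi,\sigma)$ of measure $o(1)$, uniformly in $|\xi_*|\le r$. It follows that, for large $n$,
\[
\int_{|\xi|\le r}F_n\one_{F_n>32M}\,d\xi\lesssim D_n .
\]
These bounds and dominated convergence give $|F_n-M|_1\to0$. Since $h_n^2\le|F_n-M|$, the lemma follows.
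\end{proof}

\section{Linearized Problem}\label{sec:lin}

\subsection{The fluid waves}
For $V\in\R^5$, let $\W(t)V$ be the function \eqref{wave} with
\begin{equation}\label{mpe}
\sfm=V_0,\qquad\sfp=(V_1,V_2,V_3),\qquad\sfe=(3V_0+\sqrt6\,V_4)/2 .
\end{equation}
D'Alembert's formula for radial functions gives
\[
\hat\Psi_0=\frac{\sin(\cc|k|t)}{\cc|k|}e^{-A_0|k|^2t},\qquad\hat\Psi_1=\cos(\cc|k|t)\,e^{-A_0|k|^2t},\qquad\Delta_x\Psi_2=\Psi_1-G_{A_3t}.
\]
Comparing with the list after \eqref{eig}, we find
\begin{equation}\label{What}
\hat\W(t,k)V=\sum_{j=0}^4e^{-(ia_j|k|+A_j|k|^2)t}\Big(\int(V\cdot\psi)\sqrt M\phi_j^0\,d\xi\Big)\phi_j^0\sqrt M .
\end{equation}

We shall use twice the following observation. For $t\ge1$,
\begin{equation}\label{interp}
\|f\|\le t^{-5/4}\ \text{ and }\ \|\jp x^{40}f\|\le t^{40}\qquad\Longrightarrow\qquad\|f\|_{L^1}\lesssim t^{1/3}.
\end{equation}
To see this, apply the Cauchy--Schwarz inequality separately on $|x|\le t^{21/20}$ and on its complement.

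\begin{lemma}\label{lem:W}
Let $t\ge1$, and let $\pa$ be any first-order derivative in $(t,x)$. Then
\[
\|\W(t)\|\lesssim t^{-3/4},\qquad\|\pa\W(t)\|\lesssim t^{-5/4},\qquad\|\W(t)\|_{L^1}\lesssim t^{1/2},\qquad\|\pa\W(t)\|_{L^1}\lesssim t^{1/3},
\]
and $\|\W(t)V-\mathcal H(t)\|_{L^1}\lesssim|V|\log(1+t)$. Convolution in $x$ with $\W(t)$ or $\pa\W(t)$ is uniformly bounded from $L^2_x$ to the norm $\|\cdot\|$.
\end{lemma}

\begin{proof}
The $L^2$ statements follow from \eqref{What}. By the explicit formulas, $\W$ and $\pa\W$ are $O(e^{-c|x|^2/t})$ for $|x|\ge2\cc t$. Hence $\|\jp x^{40}\W\|+\|\jp x^{40}\pa\W\|\lesssim t^{40}$, and \eqref{interp} gives the $L^1$ bound for $\pa\W$.

Let $z=(r-\cc t)/\sqrt t$. For $r\ge\cc t/2$, the terms in which all derivatives fall on the one-dimensional Gaussian give
\[
\Psi_1\simeq-\frac{g'_{A_0}(z)}{4\pi\cc t^2},\qquad\nabla\Psi_0\simeq\frac{g'_{A_0}(z)}{4\pi\cc^2t^2}\,\omega,\qquad\nabla^2\Psi_2\simeq-\frac{g'_{A_0}(z)}{4\pi\cc t^2}\,\omega\otimes\omega .
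\]
The errors are $O(t^{-5/2}e^{-cz^2}+t^{-3}\one_{r\le\cc t})$, so they are bounded in $L^1_x$. Substituting the leading terms into \eqref{wave} gives \eqref{huy}. For $r\le\cc t/2$, the functions $\Psi_1$, $\nabla\Psi_0$ and $\mathcal H$ are exponentially small in $t$, while $|\nabla^2\Psi_2|\lesssim(\sqrt t+r)^{-3}$. The diffusion waves are bounded in $L^1$. This proves the estimate of $\W V-\mathcal H$. The bound for $\|\W\|_{L^1}$ follows, since $\|\mathcal H\|_{L^1}\lesssim t^{1/2}|V|$.
\end{proof}

\begin{lemma}\label{lem:G}
Let $f$ be supported in a fixed ball $|\xi|\le r$, and let $m_f=\int\psi f\,d\xi$. Then, for $t\ge0$,
\[
\|\G^tf-\W(t+1)*_xm_f\|\lesssim\jp t^{-5/4}\|f\|_{\ell^1},\qquad
\|\G^tf-\W(t+1)*_xm_f\|_{L^1}\lesssim\jp t^{1/3}\|f\|_{\ell^1}.
\]
\end{lemma}

\begin{proof}
By linearity and translation invariance, we may suppose that $f$ is supported in $|x|\le2$. Then $|\hat f(k)/\sqrt M|_2\lesssim\|f\|$. By \eqref{semigroup}, \eqref{eig} and \eqref{What}, the symbols of the two operators differ by $O(|k|e^{-c|k|^2t}\one_{|k|\le k_0}+e^{-ct})$, with a smaller $c$. This gives the first bound.

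Duhamel's formula with respect to $\pa_t+\xi\cdot\nabla_x+\nu$, together with the gain of one weight by $K$, shows by induction on $n$ that $\|\jp\xi^n\G^tg\|\lesssim\|\jp\xi^ng\|$. The function $x_i^l\,\G^tf$ solves the linearized equation with source $l\xi_ix_i^{l-1}\G^tf$. By induction on $l$,
\[
\|\jp\xi^nx_i^l\,\G^tf\|\lesssim\jp t^l\|f\|\qquad\text{for all }n,l .
\]
Now \eqref{interp} gives the second bound.
\end{proof}

\subsection{Estimate of the long waves}
In the rest of this section, $u\in C([0,\infty);L^1_{loc}(\R^6))$ is any function such that
\begin{equation}\label{lin}
(\pa_t+\xi\cdot\nabla_x-\cL)u=N,\qquad\pa_tU+\dv_x\int\xi\,\psi u\,d\xi=s,\qquad U=\int\psi u\,d\xi .
\end{equation}
We assume that
\begin{equation}\label{linhyp}
\sup_t\iint u^2\,\Nu^{-1}d\xi\,dx<\infty,\qquad \jp\xi^2u(0)\in L^1(\R^6),
\end{equation}
and that $N\in L^1((0,T)\times\R^6)$ and $s\in L^1((0,T)\times\R^3)$ for all $T$. No bound on velocity moments of $N$ is assumed.

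\begin{lemma}\label{lem:low}
Suppose that $\|N(t)\|_{L^1}\le n_1(t)+n_2(t)$. Then, for small $\delta$ and all $T$,
\begin{align*}
\int_0^T\!\!\int_{|k|\le\delta}|\hat U|^2dk\,dt\lesssim\delta^{1/2}\Big(&\|\jp\xi^2u(0)\|_{L^1}^2+\|s\|_{L^1((0,T)\times\R^3)}^2+\|n_1\|^2_{L^1(0,T)}\\
&+\|n_2\|^2_{L^2(0,T)}+\int_0^T\!\!\iint u^2\,\Nu^{-1}d\xi\,dx\,dt\Big),
\end{align*}
with a constant which depends only on the kernel.
\end{lemma}

\begin{proof}
Fix $k$ and let $R^2=80\log(1/|k|)$. Define
\[
\phi_j^R=\phi_j^0+(\phi_j-\phi_j^0)\one_{|\xi|\le R},\qquad c_j=\int\hat u\,\phi_j^R\,M^{-1/2}d\xi,\qquad \chi=\Big(\int|\hat u|^2\,\Nu^{-1}d\xi\Big)^{1/2}.
\]
By Lemma \ref{lem:eig},
\[
|\phi_j^R-\phi_j^0|\lesssim|k|e^{\eps R^2}\sqrt M\le|k|^{3/4}\sqrt M,\qquad|\phi_j-\phi_j^R|\lesssim|k|^3e^{|\xi|^2/30}\sqrt M .
\]
The second bound and \eqref{schur} give $|(L-i\xi\cdot k-\lambda_j)\phi_j^R|\lesssim|k|^3e^{|\xi|^2/20}\sqrt M$. We test \eqref{lin} against $\phi_j^RM^{-1/2}$, using the conservation law for the part $\phi_j^0$ and the kinetic equation for the compactly supported part. Since $L$ is symmetric, we obtain
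\[
|\pa_tc_j-\lambda_jc_j|\lesssim\|s(t)\|_{L^1}+|k|^{3/4}(n_1+n_2)+|k|^3\chi .
\]
Also $|c_j(0)|\lesssim\|\jp\xi^2u(0)\|_{L^1}$, and $|\hat U|\lesssim\sum_j|c_j|+|k|\chi$ by Lemma \ref{lem:eig}. As $\operatorname{Re}\lambda_j\le-c|k|^2$, Young's inequality in time yields
\[
\|\hat U(\cdot,k)\|_{L^2(0,T)}\lesssim\frac{\|\jp\xi^2u(0)\|_{L^1}+\|s\|_{L^1}+\|n_1\|_{L^1}}{|k|}+\frac{\|n_2\|_{L^2}}{|k|^{5/4}}+|k|\,\|\chi(\cdot,k)\|_{L^2(0,T)}.
\]
Square, integrate over $|k|\le\delta$, and use Plancherel's theorem in the last term.
\end{proof}

\subsection{Particle-fluid decomposition for integrable sources}

\begin{theorem}\label{thm:lin}
Assume \eqref{lin} and \eqref{linhyp}, with $N\in L^1(\R^+\times\R^6)$ and $s\in L^1(\R^+\times\R^3)$. Let
\begin{equation}\label{amplitude}
V=\int U(0,x)\,dx+\int_0^\infty\!\!\int s\,dx\,dt .
\end{equation}
Let $\ell\ge2$ and $0<\eta<1/10$. Then
\[
\|u(t)-\W(t)V\|_{L^1(\{|x|\le t^\ell\}\times\R^3)}=o(t^{1/2})\qquad(t\to\infty).
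\]
Moreover, on $\Omega_T$ we have $u=\W V+R_*+R_\sharp$, with $R_*$ and $R_\sharp$ as in Theorem \ref{main}(ii).
\end{theorem}

\begin{proof}
Constants may depend on $u$, $\ell$ and $\eta$, but not on $T$. Put
\[
m=2\ell+2,\qquad\beta=\frac\eta{8m},\qquad R^2=8m\log T,\qquad\|f\|_{\cX_p}=\int e^{\beta|\xi|^2}\|f(\cdot,\xi)\|_{L^p_x}\,d\xi\quad(p=1,2).
\]
Thus $e^{\beta R^2}=T^\eta$ and $e^{-R^2/8}=T^{-m}$. By \eqref{schur} and the symmetry of $\mathsf k$, the operator $\cK$ is bounded on $\cX_p$, and $\cK-\cK^r$ has small norm for large $r$. The operator $\cK$ is also bounded when $\beta$ is replaced by $\beta+1/8$. By \eqref{linhyp}, $u(t)$ is bounded in that stronger version of $\cX_2$.

\smallskip\noindent\emph{Step 1: velocity cutoff.}
Let $u^<=u\one_{|\xi|\le R}$ and $u^>=u-u^<$. Then
\[
(\pa_t+\xi\cdot\nabla_x-\cL)u^<=N_1+N_2,\qquad N_1=\one_{|\xi|\le R}N,\qquad N_2=\one_{|\xi|\le R}\cK u^>-\one_{|\xi|>R}\cK u^< .
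\]
We have
\[
\|u^<(0)\|_{\cX_1}+\|N_1\|_{L^1_t\cX_1}\lesssim T^\eta,\qquad\|u^>\|_{L^\infty_t\cX_2}+\|N_2\|_{L^\infty_t\cX_2}\lesssim T^{-m}.
\]

\smallskip\noindent\emph{Step 2: extraction of the particle-like part.}
Let $\mathbb S^tf=e^{-\nu t}f(x-t\xi,\xi)$, $\ \cS f=\int_0^t\mathbb S^{t-\tau}f(\tau)\,d\tau$, and $\cZ=\cS\cK$. Then
\[
(1-\cZ)u^<=y_1^0+y_2^0,\qquad y_1^0=\mathbb S^tu^<(0)+\cS N_1,\qquad y_2^0=\cS N_2 .
\]
Here $y_1^0=O(T^\eta)$ in $\mathcal Y_1=L^1_t\cX_1\cap L^\infty_t\cX_1$, and $y_2^0=O(T^{-m})$ in $\mathcal Y_2=L^\infty_t\cX_2$. The operator $\cZ$ is bounded on both spaces. Fix $r$ so large that $\cZ'=\cZ^3-(\cS\cK^r)^3$ has norm at most $1/2$ on both. For $i=1,2$ define
\[
y_i=(1-\cZ')^{-1}y_i^0,\qquad z_i=(1+\cZ+\cZ^2)y_i,\qquad f_i=\cK^r\cS\cK^r\cS\cK^ry_i .
\]
The functions $y_i$ and $z_i$ obey the same bounds as $y_i^0$. They are continuous in time as distributions, since every term other than $y_i^0$ begins with $\cS$. We have
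\[
(1-\cZ)z_i=(1-\cZ^3)y_i=y_i^0-\cS f_i .
\]
So $g=u^<-z_1-z_2$ satisfies $(1-\cZ)g=\cS(f_1+f_2)$.

Both $f_i$ are supported in $|\xi|\le r$, and $\|f_2(t)\|\lesssim T^{-m}$. For $f_1$, the change of variables $\xi\mapsto t\xi$ in each $\cS$ gives
\[
|f_1|\lesssim\one_{|\xi|\le r}\;\Phi*_{t,x}\Phi*_{t,x}|y_1|_1,\qquad\Phi=e^{-\nu_0t}\,t^{-3}\one_{|x|\le rt}.
\]
Since $\|\Phi(t)\|_{L^{4/3}_x}\lesssim t^{-3/4}e^{-\nu_0t}$, Young's inequality shows that $\|(\Phi*_{t,x}\Phi)(t)\|_{L^2_x}\lesssim t^{-1/2}e^{-\nu_0t}$. This function is supported in $|x|\le rt$. By Minkowski's inequality,
\[
\int_0^\infty\|f_1(t)\|_{\ell^1}\,dt\lesssim T^\eta .
\]
The Volterra equation for $g$ has a unique solution which is locally bounded in time with values in $\cX_1+\cX_2$. Hence
\begin{equation}\label{gDuh}
g(t)=\int_0^t\G^{t-\tau}(f_1+f_2)(\tau)\,d\tau .
\end{equation}

\smallskip\noindent\emph{Step 3: the moments of the regular source.}
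Extend all functions by zero to $t<0$. Take moments of $(\pa_t+\xi\cdot\nabla_x-\cL)g=f_1+f_2$, write $g=u-u^>-z_1-z_2$, and use the conservation law in \eqref{lin}. This gives
\begin{equation}\label{mom}
m_{f_1}=\mathsf s-\dv_{t,x}(b_1+b_2)-m_{f_2},\qquad\mathsf s=s+\delta_{t=0}\,U(0),
\end{equation}
where
\[
b_1=\int(1,\xi)\,\psi z_1\,d\xi,\qquad b_2=\int(1,\xi)\,\psi(z_2+u^>)\,d\xi .
\]
We have $b_1=O(T^\eta)$ in $L^1_tL^1_x\cap L^\infty_tL^1_x$, and $b_2=O(T^{-m})$ in $L^\infty_tL^2_x$. The finite measure $\mathsf s$ does not depend on $T$, and its total mass is $V$.

Let $\W^+(t)=\one_{t\ge0}\W(t+1)$, and let $b_i^0$ be the time component of $b_i$. Then
\[
\W^+*_{t,x}\dv_{t,x}b_i=\W(1)*_xb_i^0(t)+\int_0^t(\nabla_{t,x}\W)(t-\tau+1)*_xb_i(\tau)\,d\tau .
\]
By \eqref{gDuh} and \eqref{mom},
\begin{equation}\label{decomp}
u=\W^+*_{t,x}\mathsf s+z_1+r_1+r_2,
\end{equation}
where
\begin{align*}
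r_1&=\int_0^t\big[\G^{t-\tau}f_1-\W(t-\tau+1)*_xm_{f_1}\big](\tau)\,d\tau-\W^+*_{t,x}\dv_{t,x}b_1,\\
r_2&=u^>+z_2+\int_0^t\G^{t-\tau}f_2(\tau)\,d\tau-\W^+*_{t,x}(m_{f_2}+\dv_{t,x}b_2).
\end{align*}
Lemmas \ref{lem:W} and \ref{lem:G} give, on $0\le t\le2T$,
\[
\sup_t\|r_1\|_{L^1}\lesssim T^{1/3+\eta},\qquad\int_0^{2T}\|r_1\|\,dt\lesssim T^\eta,\qquad\sup_t\|r_2\|_{\cX_2}\lesssim T^{1-m}.
\]
By the last bound, the $L^1$ norm of $r_2(t)$ on $\{|x|\le T^\ell\}\times\R^3$ is $O(T^{1-m+3\ell/2})=O(T^{-1})$.

\smallskip\noindent\emph{Step 4: the leading term.}
Let $r_0=\W^+*_{t,x}\mathsf s-\W V$. Then
\[
r_0(t)=\int d_{\tau,y}(t)\,\mathsf s(d\tau,dy),\qquad d_{\tau,y}(t)=\W^+(t-\tau,\cdot-y)-\W(t,\cdot).
\]
By Lemma \ref{lem:W}, uniformly in $(\tau,y)$,
\[
\|d_{\tau,y}(t)\|_{L^1}\lesssim t^{1/2},\qquad\int_T^{2T}\|d_{\tau,y}(t)\|\,dt\lesssim T^{1/4}.
\]
For fixed $(\tau,y)$, the derivative bounds improve these to $O(t^{1/3})$ and $O(T^{-1/4})$. By dominated convergence,
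\[
\|r_0(t)\|_{L^1}=o(t^{1/2}),\qquad\int_T^{2T}\|r_0\|\,dt=o(T^{1/4}).
\]
Taking $T=t$ in \eqref{decomp} proves the first claim. For the second, take $R_*=z_1+r_2$ and $R_\sharp=r_0+r_1$.
\end{proof}

\section{Nonlinear Problem}\label{sec:non}

Let $F$ be an admissible solution whose datum satisfies \eqref{data}. The estimates of Section \ref{sec:coll} apply at almost every $(t,x)$, and we keep the notation of that section. Constants may now depend on $H_0$ and $I_0$.

For fixed $\xi$, $F^\flat$ is a Lipschitz $C^1$ function of $\log(1+F/M)$. The chain rule along characteristics gives
\begin{equation}\label{ueq}
(\pa_t+\xi\cdot\nabla_x)u=S,\qquad(\pa_t+\xi\cdot\nabla_x)\zeta=2\jp\xi^8uS .
\end{equation}
By \eqref{S1} and \eqref{Ibounds}, $\jp\xi^2S\in L^1_{loc}(dt\,dx;L^1_\xi)$. So we may take moments, and $u$ satisfies \eqref{lin} with $N=S-\cL u$. The bounds \eqref{linhyp} follow from \eqref{elem}, \eqref{moments} and \eqref{data}. By \eqref{S2} and \eqref{Ibounds}, $|s|\lesssim D+\mathfrak h$, so $s$ is integrable on every slab $(0,T)\times\R^3$. Subtracting from the conservation laws in Definition \ref{def}, we find
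\begin{equation}\label{excess}
\Dv_{t,x}\Big[\mathsf A+\begin{pmatrix}0&0\\0&\Sigma\end{pmatrix}\Big]=-(s_0,s_1,s_2,s_3),\qquad\int\tr\mathsf A(t)\,dx\lesssim1 .
\end{equation}

\subsection{Compensated integrability}
Serre's theorem \cite[Theorem 2.3]{Serre} implies that every smooth, compactly supported field $\mathsf T$ of nonnegative symmetric $4\times4$ matrices on $\R^4$ satisfies
\begin{equation}\label{serre}
\int(\det\mathsf T)^{1/3}\le C\,\|\Dv\mathsf T\|_{L^1}^{4/3}.
\end{equation}
We need a version which is linear in the divergence.

\begin{lemma}\label{lem:CI}
Let $\mathsf T(t)$, $0<t<T$, be a nonnegative symmetric matrix-valued measure on $\R^3$. Suppose that $\int\tr\mathsf T(t)\le H$ for almost all $t$, and that $\Dv_{t,x}\mathsf T\in L^1((0,T)\times\R^3)$. Let $\mathsf T_0$ be a matrix-valued function with $0\le\mathsf T_0\le\mathsf T$. Then
\[
\int_0^T\!\!\int(\det\mathsf T_0)^{1/3}dx\,dt\le C(1+H)^{4/3}\big(1+\|\Dv\mathsf T\|_{L^1}\big),
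\]
with $C$ independent of $T$.
\end{lemma}

\begin{proof}
Divide $(0,T)$ into at most $1+\|\Dv\mathsf T\|_{L^1}$ intervals $I$ with $\int_I\int|\Dv\mathsf T|\le1$. Let $\chi_1\in C_c^\infty(I;[0,1])$ have total variation at most $2$, and let $\chi_2$ be a spatial cutoff equal to one near the origin. The divergence of $\chi_1(t)\chi_2(x/n)\mathsf T$ has total mass at most $1+CH(1+|I|/n)$. Mollify this field and apply \eqref{serre}. The determinant is monotone on nonnegative matrices, so Fatou's lemma allows us to pass to $\mathsf T_0$. Let $n\to\infty$ and $\chi_1\uparrow\one_I$, and sum over the intervals.
\end{proof}

\subsection{A global space-time estimate}

\begin{theorem}\label{thm:st}
There is a constant $C$, depending only on $H_0$, $I_0$ and the kernel, such that
\[
\int_0^\infty\!\!\int\Big[\min\Big(1,\int(\sqrt F-\sqrt M)^2d\xi\Big)+J+|s|+|N|_1\Big]dx\,dt\le C .
\]
\end{theorem}

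\begin{proof}
Fix $T$. In this proof $\iint$ and all space-time norms refer to $(0,T)\times\R^3$. Let $\cE=\iint\E$. Then $\cE\le H_0T<\infty$, and we shall bound $\cE$ independently of $T$.

\smallskip\noindent\emph{Step 1: dense regions.}
By \eqref{excess} and Lemma \ref{lem:CI}, $\iint J\lesssim1+\iint|s|<\infty$. By \eqref{S2} and \eqref{Ibounds}, $\iint|s|\lesssim1+(\cE+\iint J)^{1/2}$. Therefore
\begin{equation}\label{step1}
\iint(J+|s|)\lesssim1+\cE^{1/2},\qquad\iint\Theta\lesssim1+\cE .
\end{equation}
In particular $N$ is integrable on the slab, by \eqref{S4}.

\smallskip\noindent\emph{Step 2: regions far from $M$.}
Let $\mathsf T=\int(1,\xi)\otimes(1,\xi)\,\zeta\,d\xi$. Its trace is $O(\E)$. By \eqref{ueq}, \eqref{S3} and \eqref{step1}, $\|\Dv\mathsf T\|_{L^1}\lesssim1+\cE^{1/2}$.

We have $\det\mathsf T=\rho_\zeta^4\det\mathsf C$, where $\mathsf C$ is the covariance matrix of the probability density $\zeta/\rho_\zeta$. By Chebyshev's inequality, half of the mass of this density lies in an ellipsoid of volume $O((\det\mathsf C)^{1/2})$. Since $\zeta$ is bounded, $\det\mathsf C\gtrsim\rho_\zeta^2$. Thus $(\det\mathsf T)^{1/3}\gtrsim\rho_\zeta^2$. Lemmas \ref{lem:CI} and \ref{lem:rigid} now give $\iint\E^2\lesssim1+\cE^{1/2}$. By the Cauchy--Schwarz inequality and \eqref{micro},
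\begin{equation}\label{step2}
\iint|u^\perp|_1^2\lesssim1+\cE^{3/4},\qquad\cE\lesssim1+\cE^{1/2}+\iint|U|^2 .
\end{equation}

\smallskip\noindent\emph{Step 3: short waves.}
Let $\Xi(\xi)$ be the vector of all monomials of degree at most three. Define a first-order operator with constant coefficients by
\[
\mathcal P U=\int_{|\xi|\le1}\Xi\,(\pa_t+\xi\cdot\nabla_x)(U\cdot\psi)\,d\xi .
\]
Its symbol is injective at every $(\tau,k)\ne0$. Indeed, for $V\in\mathbb C^5\setminus\{0\}$, the function $(\tau+\xi\cdot k)(V\cdot\psi)$ is a nonzero polynomial of degree at most three, so it is not orthogonal to $\Xi$. The symbol therefore has a smooth left inverse which is homogeneous of degree $-1$.

Let $\bar U=U\one_{(0,T)}(t)$. Integrating the first equation in \eqref{ueq} against $\Xi M^{-1}\one_{|\xi|\le1}$ gives, on $\R^4$,
\[
\mathcal P\bar U=g_1+g_2+\dv_{t,x}g_3+\delta_{t=0}\,g_4-\delta_{t=T}\,g_5 .
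\]
Here $g_1+g_2$ is a moment of $S$. By \eqref{S1} and \eqref{Ibounds}, it can be split so that $|g_1|\lesssim D+J$ and $|g_2|\lesssim\sqrt D$. Moreover $|g_3|\lesssim|u^\perp|_1$. The functions $g_4$ and $g_5$ are moments of $u(0)$ and $u(T)$, and are bounded in $L^2_x$.

Let $\Pi_\delta$ be a smooth space-time Fourier multiplier with values in $[0,1]$, equal to one for $|(\tau,k)|\le\delta/2$ and to zero for $|(\tau,k)|\ge\delta$. The product of $1-\Pi_\delta$ and the left inverse is a classical symbol of order $-1$. It has an integrable kernel and maps $H^{-1}(\R^4)$ to $L^2(\R^4)$. By \eqref{step1} and \eqref{step2}, we can therefore write $\bar U=\Pi_\delta\bar U+U_1+U_2$ with
\[
\|U_1\|_{L^1(\R^4)}+\|U_2\|_{L^2(\R^4)}^2\le C_\delta(1+\cE^{3/4}).
\]
Since $\bar U$ is bounded, $|\bar U|^2\lesssim|\Pi_\delta\bar U|^2+|U_1|+|U_2|^2$. Plancherel's theorem gives
\begin{equation}\label{step3}
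\iint|U|^2\lesssim\int_0^T\!\!\int_{|k|\le\delta}|\hat U(t,k)|^2dk\,dt+C_\delta(1+\cE^{3/4}).
\end{equation}

\smallskip\noindent\emph{Step 4: long waves.}
By \eqref{S4}, Lemma \ref{lem:low} applies with $n_1=C\int(D+J)\,dx$ and $n_2=C\int\E\,dx$. Since $\int\E\,dx\le H_0$, we have $\|n_2\|_{L^2}^2\lesssim\cE$. Using also \eqref{moments} and \eqref{step1}, the first term on the right of \eqref{step3} is $O(\delta^{1/2}(1+\cE))$. With \eqref{step2},
\[
\cE\le C\delta^{1/2}\cE+C_\delta(1+\cE^{3/4}),
\]
where $C$ does not depend on $\delta$ or $T$. Choosing $C\delta^{1/2}\le1/2$ gives $\cE\lesssim1$. The other bounds follow from \eqref{step1} and \eqref{S4}.
\end{proof}

\subsection{Nonlinear fluid structure}

\begin{proof}[Proof of Theorem \ref{main}]
We may suppose that $\eta<1/10$. By Theorem \ref{thm:st}, Theorem \ref{thm:lin} applies to $u$. Recall that $F=M+u+F^e$, and that $\iint\jp\xi^2F^e(t)\,d\xi\,dx\lesssim1$. Together with Lemma \ref{lem:W}, this proves (i) and (ii), with amplitudes given by \eqref{mpe} and \eqref{amplitude}. It remains to prove (iii) and (iv), and to identify the mass and the momentum.

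If $F^e>0$, then $F>2M$. By \eqref{elem}, $\int M\one_{F>2M}\,d\xi\lesssim\E$. So Theorem \ref{thm:st} gives the first part of (iii).

The tensor in \eqref{excess} has finite mass on bounded time intervals, so we may integrate that equation over $x\in\R^3$. The local mass and momentum of $F^e$ are continuous in time, because $F\in C(L^1_{loc})$ and the second moment of $F^e$ is bounded. Hence, for all $t$,
\begin{equation}\label{balance}
\iint\psi_jF^e(t)\,d\xi\,dx=\iint\psi_jF^e(0)\,d\xi\,dx-\int_0^t\!\!\int s_j\,dx\,d\tau,\qquad0\le j\le3 .
\end{equation}
In particular the mass of $F^e(t)$ has a limit. For $a\ge10$, splitting at the level $F=aM$ gives
\[
\iint F^e(t)\,d\xi\,dx\lesssim a\int\E(t)\,dx+\frac{H_0}{\log a}.
\]
The function $t\mapsto\int\E\,dx$ is integrable and $a$ is arbitrary, so the limit is zero. This completes (iii).

By the Cauchy--Schwarz inequality, the momentum of $F^e(t)$ tends to zero as well. Letting $t\to\infty$ in \eqref{balance} and using \eqref{amplitude}, we obtain
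\[
V_j=\iint\psi_j\big(u(0)+F^e(0)\big)\,d\xi\,dx=\iint\psi_j(F_0-M)\,d\xi\,dx,\qquad0\le j\le3 .
\]
Under the hypotheses of (iv), \eqref{balance} holds also for $j=4$. By H\"older's inequality between the mass and the third moment, the energy of $F^e(t)$ tends to zero. So the last formula holds for $j=4$, which is (iv).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
On the front, $dx=t^{5/2}(\cc+z/\sqrt t)^2\,dz\,d\omega$. The first limit is therefore a consequence of (i).

For the second, cover a compact interval of $t$ by finitely many intervals $[t_0,2t_0]$, and use (ii) with $T=\lambda t_0$. After the rescaling, $\lambda^{3/2}R_\sharp$ tends to zero in $L^1_tL^2_{y,\xi}$, and $\lambda^{3/2}R_*$ is $O(\lambda^{\eta-1})$ in $L^1_{loc}$. By (iii), the rescaled set $\{F^e>0\}$ has measure $O(\lambda^{-5/2})$ in every compact set. Finally, in the region $|x|\lesssim\sqrt t$, the functions $\Psi_0$, $\Psi_1$ and $\Psi_2+\Delta_x^{-1}G_{A_3t}$ are exponentially small together with their derivatives. Thus the rescaled $\mathcal W$ converges to the stated limit.
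\end{proof}

\section{The trilinear estimate}\label{sec:tri}

We prove Proposition \ref{prop:tri}. Let $n(\xi)=(e^{|\xi|^2/8}\,\Nu)^{1/2}$. This is a Gaussian, and $\sqrt{XZ}=n\sqrt{F'F'_*F_*}$. The surface integral of $n$ over any sphere is bounded by a constant, so
\begin{equation}\label{sphere}
\int_{S^2}n(\xi')\,d\sigma\lesssim\jp v^{-2}.
\end{equation}
By the Cauchy--Schwarz inequality and the exchange of pre- and post-collisional velocities,
\[
\cI\le\Big(\int FF_*\,n(\xi')\,\jp v^2\,d\mu_0\Big)^{1/2}\Big(\int F_*\,n(\xi)\,|v|^{2\gamma}\jp v^{-2}\,d\mu_0\Big)^{1/2}\lesssim\rho^{3/2}.
\]
We used $\gamma\le1$ in the second factor. This is the first assertion.

For the second assertion, let $\rho\ge\rho_0\ge1$, and let $P$ be the probability measure $F\,d\xi/\rho$. We shall choose small constants $\delta_0\le1/2$ and $\delta_1$, in this order, and then $\rho_0$. There are $r_0>0$ and $\xi_0\in\R^3$ such that the ball $|\xi-\xi_0|\le r_0$ has $P$-measure at least $1-\delta_0$, while every ball of radius $r_0/2$ has $P$-measure less than $1-\delta_0$. Put
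\[
p(r)=P(|\xi-\xi_0|>r),\qquad\tilde D=D+J .
\]

\begin{lemma}\label{lem:tail}
If $\delta_0$ is small enough, then for $r\ge2r_0$,
\[
\rho^2r^\gamma p(r)\lesssim D+\rho^2r_0^\gamma(r_0/r)^{10}.
\]
\end{lemma}

\begin{proof}
For $r\ge8r_0$, apply \eqref{count} to
\[
\cA=\{|\xi-\xi_0|>r,\ \ |\xi_*-\xi_0|\le r_0,\ \ \pi/3\le\theta\le2\pi/3\}.
\]
On $\cA$ we have $|v|\ge7r/8$. The distances from $\xi_*$ to $\xi'$ and $\xi'_*$ are $|v|\cos(\theta/2)$ and $|v|\sin(\theta/2)$, and both are at least $|v|/2$. So $\xi'$ and $\xi'_*$ both lie at distance more than $r/4$ from $\xi_0$. Therefore
\[
\rho^2p(r)\le C_1\big(\rho^2p(r/4)^2+r^{-\gamma}D\big),
\]
where $C_1$ depends only on $b$. Since $p(r/4)\le\delta_0$, the function $y(r)=\rho^2r^\gamma p(r)$ satisfies
\[
y(r)\le4C_1\delta_0\,y(r/4)+C_1D .
\]
Choose $4C_1\delta_0\le4^{-10}$ and iterate, starting from $y\le8\rho^2r_0^\gamma$ on $[2r_0,8r_0]$.
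\end{proof}

\begin{lemma}\label{lem:core}
If $\rho_0$ is large enough, then $\tilde D\gtrsim\rho^{4/3}\min(r_0^\gamma,r_0^2)$.
\end{lemma}

\begin{proof}
Take $\rho_0=\delta_1^{-2}\int\Nu\,d\xi$. Then $F^\flat$ has mass at most $\delta_1^2\rho$, and $F^e$ has mass at least $\rho/2$. Let $\varsigma^2$ be the smallest eigenvalue of the covariance matrix of $F^e$, normalized to a probability density. Then $J\gtrsim\rho^{4/3}\varsigma^2$, and we are done if $\varsigma\ge\delta_1^2r_0$.

Otherwise, by Chebyshev's inequality, there is a slab $\Pi\subset\R^3$ of half-width $\delta_1r_0$ with $P(\R^3\setminus\Pi)\le2\delta_1^2$. Apply \eqref{count} to
\[
\cA=\{|v|>r_0/2,\ \ \xi'\notin\Pi,\ \ \xi'_*\notin\Pi\}.
\]
By the choice of $r_0$, the pairs with $|v|>r_0/2$ have $P\otimes P$-measure at least $\delta_0$. For such a pair, $\xi'$ and $\xi'_*$ range over a sphere of radius at least $r_0/4$. Only a fraction $O(\delta_1)$ of this sphere lies in $\Pi$. Since $b$ is bounded, for small $\delta_1$ we get
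\[
\int_\cA Y\,d\mu_0\ge c\,\delta_0\rho^2,\qquad\int_\cA X\,d\mu_0\le C\delta_1^4\rho^2,
\]
with $c$ and $C$ depending only on $b$. If $\delta_1$ is small in terms of $\delta_0$, then $D\gtrsim\rho^2r_0^\gamma$.
\end{proof}

We now finish the proof. Let
\[
r_1=2\rho^{1/9}\max(r_0,r_0^{4/5}),\qquad\varphi(r)=\min(r^\gamma,r^{5/2}).
\]
If $r_0\le1$, then $\rho\varphi(r_1)\lesssim\rho^{23/18}r_0^2$. If $r_0\ge1$, then $\rho\varphi(r_1)\lesssim\rho^{10/9}r_0^\gamma$. In both cases,
\[
\rho^2r_0^\gamma(r_0/r_1)^{10}\le\rho^{8/9}\min(r_0^\gamma,r_0^2).
\]
Lemmas \ref{lem:tail} and \ref{lem:core} thus give
\begin{equation}\label{tails}
\rho\varphi(r_1)\lesssim\tilde D,\qquad p(r)\lesssim\frac{\tilde D}{\rho^2r^\gamma}\quad(r\ge r_1),\qquad p(r)\lesssim\frac{\tilde D}{\rho\,\varphi(r)}\quad(r>0).
\end{equation}
The last bound follows from the second one when $r\ge r_1$. When $r\le r_1$, it follows from the first one and $p\le1$.

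For the collisions with $|v|\le2r_1$ we use $\Lambda\le Z$. Their contribution to $\cI$ is
\[
\lesssim\rho\,r_1^\gamma\min(1,r_1^3)\le\rho\varphi(r_1)\lesssim\tilde D .
\]

We divide the remaining collisions into the sets
\[
\cA_{r,\delta}=\{r<|v|\le2r,\ \ \delta/2<\sin\theta\le\delta\},\qquad r=2^ir_1\ (i\ge1),\qquad\delta=2^{-j}\ (j\ge0).
\]
Each of them is invariant under the exchange of pre- and post-collisional velocities. On $\cA_{r,\delta}$ we have $|\xi'-\xi'_*|>r$, and the three points $\xi'$, $\xi'_*$, $\xi_*$ are at mutual distances larger than $r\delta/4$. Hence one of them is at distance more than $r/2$ from $\xi_0$, and a different one is at distance more than $r\delta/8$ from $\xi_0$. So $\sqrt{F'F'_*F_*}$ is bounded by a sum of six terms
\[
\sqrt{F_1(\xi')F_2(\xi'_*)F_3(\xi_*)},
\]
in which the $F_i$ are restrictions of $F$ with masses $\rho$, $\rho\,p(r/2)$ and $\rho\,p(r\delta/8)$, in some order.

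For fixed $v$, the allowed directions $\sigma$ have measure $O(\delta^2)$. By the Cauchy--Schwarz inequality and \eqref{sphere},
\begin{align*}
\int_{\cA_{r,\delta}}n\sqrt{F_1(\xi')F_2(\xi'_*)F_3(\xi_*)}\,d\mu
&\le\Big(\int_{\cA_{r,\delta}}F_1(\xi)F_2(\xi_*)\,n(\xi')\,d\mu\Big)^{1/2}\Big(\int_{\cA_{r,\delta}}F_3(\xi_*)\,n(\xi)\,d\mu\Big)^{1/2}\\
&\lesssim r^\gamma\big[\min(\delta^2,r^{-2})\;\delta^2\min(1,r^3)\;|F_1|_1|F_2|_1|F_3|_1\big]^{1/2}\\
&\lesssim r^\gamma\delta^{3/2}\min(r^{3/2},r^{-1/2})\,\rho^{3/2}\sqrt{p(r/2)\,p(r\delta/8)} .
\end{align*}
In the last line we used $\min(\delta^2,r^{-2})\le\delta\min(1,r^{-1})$. Now $r/2\ge r_1$ and $\varphi(r\delta/8)\gtrsim\delta^{5/2}\varphi(r)$. By \eqref{tails}, the last expression is
\[
\lesssim\tilde D\,\delta^{1/4}\,r^{\gamma/2}\varphi(r)^{-1/2}\min(r^{3/2},r^{-1/2})\le\tilde D\,\delta^{1/4}\min(r^{1/4},r^{-1/2}).
\]
The sum over $i$ and $j$ is $O(\tilde D)$, uniformly in $r_1$. Hence $\cI\lesssim D+J$, and Proposition \ref{prop:tri} is proved.\qed

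\end{document}
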